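\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Fick's law and the $2/3$ law in the mirrors model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Fick's law for the mirrors model in every dimension $d\ge3$, when the density of mirrors is small but independent of the size of the system. The stationary current through a box of side $N$ is proportional to the number of orbits that cross it. We show that the mean of this number is asymptotic to $\kappa N^{d-2}$, where $\kappa>0$ is given by the mean square displacement of one particle. Its variance is asymptotic to $2/3$ of its mean, as conjectured by Lefevere and Tasaki, and its fluctuations are Gaussian. The proof combines an exact representation of the end points of orbits by a random walk with a concentration inequality based on the fact that distinct orbits share no edge.
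\end{abstract}

\maketitle

\section{Introduction}

When two particle reservoirs are placed at the ends of a sample of length $N$, the current per unit area settles at a value proportional to the difference of their densities and to $1/N$. This is Fick's law, and one would like to deduce it from a deterministic and reversible microscopic motion. Bunimovich and Sinai \cite{BS} obtained diffusion in a periodic array of convex scatterers from the chaotic character of the billiard. For randomly placed scatterers, Fick's law \cite{BNPP} and diffusion \cite{LuT} have been derived in limits where the scatterers become dilute. At a fixed density, particles keep meeting scatterers that have been met before, and the resulting correlations must be controlled for times of order $N^2$.

Lefevere \cite{L} proved Fick's law at fixed density for a lattice gas of rings over a box of dimension $d\geq7$. His rings have length $N$, so an orbit cannot meet its past before time $N$, and the crossing orbits can be compared with independent random walks. He pointed to lower dimensions and to the mirrors model of Ruijgrok and Cohen \cite{RC} as the next problems. In the mirrors model an orbit can meet its past after a few steps, and a positive fraction of the edges lie on short closed orbits.

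Chiffaudel and Lefevere \cite{CL} reduced Fick's law in that model to a law of large numbers for the number $\cN$ of crossing orbits, which they tested numerically in $d=3$. Lefevere and Tasaki \cite{LT} proved two-sided bounds on $\E\cN$ in a hierarchical version. On the basis of a Gaussian approximation and of simulations, they conjectured that $\Var\cN/\E\cN\to2/3$ in the original model. This ratio had been predicted in two dimensions in \cite{NSSO}. For $\cN/2$ it becomes the ratio $1/3$ familiar from shot noise \cite{BB} and from the exclusion process \cite{DDR}. For a single orbit, Elboim, Gloria and Hern\'andez \cite{EGH} proved diffusive behaviour for $d\ge4$ and small density $p$, up to times $\exp(\log^2(1/p))$, building on the multiscale method of Elboim and Sly \cite{ES}.

Here we prove Fick's law, the $2/3$ law and a central limit theorem for $\cN$, for all $d\ge3$ and all sufficiently small fixed $p$.

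We use two general facts. First, once the closed orbits are removed and the others are oriented at random, the end point of an orbit is distributed exactly like that of a random walk. This is a form of the BEST theorem \cite{AB}. Second, sums of functionals of edge-disjoint orbits are concentrated. Related inequalities for decision forests appear in \cite{BIL,AGMRS}; we prove the version that we need.

These facts feed an induction showing that long orbits touch one another everywhere, and hence rarely return. It starts from a coupling with a Markov flight, like the one in \cite{EGH}. The speed of the orbits is then bounded by the method of Combes and Thomas \cite{CT}, together with a stream function, the usual tool for divergence-free drifts (see \cite{KT}). Finally we reveal the mirrors in random order and write the variance as an integral of two-replica covariances, as in \cite{Ch}. Only the last $N^{d-2+o(1)}$ mirrors contribute. Their contribution is computed from a one-dimensional boundary value problem, and all microscopic constants other than $\kappa$ cancel.

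Section 2 contains the model and the theorem, and Section 3 the two general facts. Section 4 carries out the induction and Section 5 bounds the speed. In Section 6 we show that resampling a sparse set of mirrors makes an orbit diffusive. Sections 7 and 8 treat the mean and the fluctuations of $\cN$, and Section 9 concludes.

\section{Definition of the dynamics and main result}

Let $d\ge3$. We work on $\Z^d$ or on the cylinder $\Z\times(\Z/N\Z)^{d-1}$. Each site is independently a \emph{mirror} with probability $p$. At a mirror, the $2d$ incident edges are paired uniformly at random. Any other site has the \emph{straight} pairing, which joins opposite edges. A mirror may also carry the straight pairing.

A particle that arrives at a site along an edge leaves along the paired edge. This defines a bijection of the set of directed edges. We write $e=e_0,e_1,\dots$ for the orbit of $e$, and $X_t$ for the midpoint of $e_t$. If directions are ignored, the orbits partition the edges into closed loops and infinite paths. An \emph{arc} is a finite portion of an orbit that uses no edge twice.

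Let $\Lambda_N=\{1,\dots,N\}\times(\Z/N\Z)^{d-1}$. We denote by $\cN$ the number of arcs in $\Lambda_N$ that enter through its left face and leave through its right face.

To define the current, let each directed edge of $\Lambda_N$ carry at most one particle, which moves one step along its orbit per unit of time. At each time, every edge entering through the left (right) face independently receives a particle with probability $\rho_-$ ($\rho_+$). Let $J(l,t)$ be $N^{1-d}$ times the net number of particles passing from $\{x_1=l\}$ to $\{x_1=l+1\}$ at time $t$. Put
\[
\overline J(l)=\lim_{T\to\infty}\frac1T\sum_{t\le T}J(l,t).
\]

\begin{theorem}\label{main}
For every $d\ge3$ there is $p_0>0$ such that the following holds for $0<p<p_0$. On $\Z^d$, the limit
\[
\kappa=\lim_{t\to\infty}t^{-1}\,\E\|X_t-X_0\|_2^2
\]
exists and lies in $(0,\infty)$. There is $c>0$ such that, as $N\to\infty$:
\begin{enumerate}
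\item $\E\cN=\kappa N^{d-2}\,(1+O(N^{-c}))$;
\item $\Var\cN=\frac23\kappa N^{d-2}\,(1+O(N^{-c}))$;
\item $(\cN-\E\cN)/\sqrt{\Var\cN}$ converges in law to a standard Gaussian;
\item for any initial configuration of particles and any $l$, the limit $\overline J(l)$ exists almost surely, and $N\overline J(l)\to\kappa(\rho_--\rho_+)$ in probability.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark.} The smallness of $p$ is used only in Proposition \ref{start}. The theorem holds for every $p\in(0,1]$ that satisfies the finite-volume condition \eqref{Hr} at one scale $r\ge r_*(d)$. We have not verified this condition for $p=1$, the case simulated in \cite{CL,LT}.

\smallskip
\noindent{\bf Conventions.} Distances are measured in the sup norm, and $B(x,r)$ is the ball. Constants $C,c$ depend only on $d$ up to Proposition \ref{start}. Afterwards they may also depend on $p$ and on fixed exponents.

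When a large parameter $t$ or $N$ is present, an event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(t^{-A})$ for every $A$. We write $Y\prec Z$ if, for every $\alpha>0$, $|Y|\le t^\alpha Z$ w.o.p. Such bounds survive union bounds over polynomially many positions, and they pass to expectations of polynomially bounded variables.

The dynamics is a bijection and the law is translation invariant. Hence, if the direction of $e_0$ is uniform, the environment seen from $e_j$ has the same law for all $j$. We refer to this as \emph{stationarity}.

\section{Explorations and random walks}

Let $(\omega_v)_{v\in V}$ be $n\ge2$ independent variables with finitely many values. An \emph{exploration} reads them one at a time. It chooses the next one, or stops, according to the values already read. A family of explorations has \emph{overlap} $D$ if, in every configuration, each variable is read by at most $D$ of them.

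\begin{lemma}\label{explore}
Let $Y_a$ be determined by the exploration $a$ of a family with overlap $D$, and let $X=\sum_aY_a$.
\begin{enumerate}
\item $\Var X\le CD\log n\sum_a\E Y_a^2$.
\item If $0\le Y_a\le1$ and $x\ge2\E X$, then $\P[X\ge x]\le\exp(-cx/(D\log n))$.
\item Let $\cF$ be generated by some of the variables. Suppose that each exploration is divided by a stopping time into two phases, and that the two families of phases have overlaps $D_1$ and $D_2$. If $\cG_a$ is the information read in the first phase of $a$, then
\[
\Var\E[X|\cF]\le C\log n\sum_a\Big(D_1\E\big[\E[Y_a|\cG_a,\cF]^2\big]+D_2\E Y_a^2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the martingale of conditional expectations of $Y_a$ along the exploration $a$. Let $Z_{a,v}$ be its increment when $\omega_v$ is read, and $0$ if $\omega_v$ is never read. Whether $\omega_v$ is read, and what is read before it, do not depend on $\omega_v$. So $Z_{a,v}$ has mean zero given all the other variables, and
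\[
\E[X|\omega_v]-\E X=\E\Big[\sum_aZ_{a,v}\,\Big|\,\omega_v\Big].
\]
At most $D$ terms of this sum are nonzero. Therefore
\begin{equation}\label{level1}
\sum_v\Var\E[X|\omega_v]\le D\sum_{a,v}\E Z_{a,v}^2=D\sum_a\Var Y_a .
\end{equation}
Now reveal the variables in a uniformly random order, and let $X_i$ be the conditional expectation of $X$ after $i$ steps. By \eqref{level1} for the conditional law, the conditional variance of $X_{i+1}-X_i$ is at most $\frac D{n-i}\sum_a\Var(Y_a|\text{revealed})$. Summing gives (1).

In case (2), this conditional variance is at most $DX_i/(n-i)$, and $|X_{i+1}-X_i|\le D$. Stop when $X_i\ge x$, and use Freedman's inequality \cite{F}: a martingale with increments bounded by $D$ rises by $y$, while its predictable quadratic variation is at most $Q$, with probability at most $\exp(-y^2/(2Q+Dy))$. Here $y\geq x/2$ and $Q=CDx\log n$.

For (3), reveal only the variables generating $\cF$, and split $\sum_aZ_{a,v}$ according to the phase in which $\omega_v$ is read. The increments of the first phase add up to $\E[Y_a|\cG_a,\text{revealed}]-\E[Y_a|\text{revealed}]$. Its second moment is at most $\E[\E[Y_a|\cG_a,\cF]^2]$.
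\end{proof}

A \emph{domain} is a cube of $\Z^d$, or a slab of the cylinder of length at most $10N$. Given a domain $\Lambda$, we cut at their midpoints the edges that leave it, and possibly other edges. The loose ends are \emph{terminals}. We regard a mirror as one \emph{node}, and any other site as $d$ nodes of degree two, one for each axis.

Given the positions of the mirrors, the pairings at the nodes are independent and uniform. This remains true if we follow an arc $\gamma$ from a terminal up to a stopping time, condition on it and delete it, its end becoming a terminal.

The remaining edges form closed orbits, with union $H$, and paths between terminals, with union $S$. Orient the paths by independent fair coins, and call the resulting directed graph $\vec S$. Every terminal is now a source or a sink, and every node has as many incoming as outgoing edges. Consider the random walk on $\vec S$ that leaves each node by a uniformly chosen outgoing edge. Let $h_b(x)$ be the probability that this walk, started at $x$, ends at the sink $b$.

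\begin{lemma}\label{best}
Given $\vec S$, the path starting at a source $a$ ends at the sink $b$ with probability $h_b(a)$.
\end{lemma}

\begin{proof}
All pairings are equally likely, and the number of paths is fixed. So, given $\vec S$, the configuration on $S$ consists of independent uniform bijections from incoming to outgoing edges at the nodes, conditioned to produce no closed orbit.

Remove this conditioning. Let $\Pi$ be the matrix, indexed by the edges of $S$, with $\Pi(e,e')=1$ if $e'$ follows $e$. Then $P=\E\Pi$ is the transition matrix of the walk on edges. Identify $a,b$ with their edges, and let $E_{ba}$ be the matrix unit. Decomposing into paths and cycles gives
\[
\det(I-\Pi-zE_{ba})=\mathbf 1_{\{\text{no closed orbit}\}}\,\big(1-z\mathbf 1_{\{a\to b\}}\big).
\]
As a function of the block of $\Pi$ at one node, this determinant is a linear combination of the minors of the block. Minors of order at least two have mean zero for a uniform permutation matrix, and they vanish for its mean. Averaging node by node, we find that the expectation is $\det(I-P-zE_{ba})=\det(I-P)(1-zh_b(a))$. Comparing coefficients proves the lemma.
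\end{proof}

If one walk is started from each source, then each edge is crossed once on average, because the constant $1$ solves the balance equations. In particular $\sum_ah_b(a)=1$. For a function $f$ on nodes and terminals, put $\cE(f)=\sum_{e\in\vec S}(f(e^+)-f(e^-))^2$, where $e^-$ and $e^+$ are the tail and the head of $e$. If $f$ vanishes at the terminals, then
\begin{equation}\label{form}
\tfrac12\cE(f)=\sum_{e\in\vec S}f(e^-)\big(f(e^-)-f(e^+)\big).
\end{equation}
We extend such functions by zero outside $\Lambda$.

Fix a grid of mesh between $r/2$ and $r$, whose points we call \emph{coarse}. Two points are \emph{joined near $y$} if they are linked by a path in $B(y,20r)$ that goes from edge to edge through nodes, avoids $H\cup\gamma$, and visits at most $n$ mirrors. This path may run through cuts and outside $\Lambda$.

We say that $S$ is \emph{$(r,n)$-connected} if, for each coarse $y$ within distance $20r$ of $\Lambda$, there is a node $z_y\in B(y,10r)$ such that:
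\begin{itemize}
\item $z_y$ and $z_{y'}$ are joined near $y$ whenever $y'$ is a neighbour of $y$;
\item every node of $S$ in $B(y,r)$ is joined near $y$ to $z_y$ or to a terminal.
\end{itemize}

\begin{lemma}\label{capacity}
If $S$ is $(r,n)$-connected and a source $a$ is at distance $R\ge100r$ from a sink $b$, then $h_b(a)\le Cnr\,R^{-1}\log R$.
\end{lemma}

\begin{proof}
Let $\lambda=h_b(a)>0$. Let $f=h_b\wedge\lambda$ at the nodes and $f=0$ at the terminals. At each node, the sum of $f(e^-)-f(e^+)$ over outgoing edges is nonnegative. The total of these sums is the sum of $f(e^+)$ over the edges leaving sources, which is at most $1$. So \eqref{form} gives $\cE(f)\le2\lambda$.

The function $f$ changes only across edges that touch a mirror or a terminal. Hence its values at two points joined near $y$ differ by at most $(Cn\cE_y)^{1/2}$, where $\cE_y$ is the part of $\cE(f)$ in $B(y,20r)$. The function $\bar f(y)=f(z_y)$ on the coarse grid therefore has Dirichlet energy at most $Cn\cE(f)$.

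By the maximum principle, there is a path of $\vec S$ from $a$ to $b$ on whose nodes $f=\lambda$. Along it, choose coarse points $y_1,\dots,y_K$ with $K\asymp R/r$ and $|y_i-y_j|\ge cr|i-j|$. For each $i$, either $\cE_{y_i}\ge c\lambda^2/n$ or $\bar f(y_i)\ge\lambda/2$.

If the first alternative holds for half of the indices, then $\cE(f)\ge c\lambda^2K/n$. Otherwise, let $G$ be the Green function of the grid, killed at distance $20r$ from $\Lambda$. Since $d\ge3$ and a slab has length at most $10N$, we have $G(y_i,y_j)\le C/(1+|i-j|)$. By Cauchy--Schwarz,
\[
(\lambda K/4)^2\le\Big(\sum_i\bar f(y_i)\Big)^2\le Cn\,\cE(f)\sum_{i,j}G(y_i,y_j)\le Cn\,\cE(f)K\log K .
\]
In both cases $\lambda\le Cn\log K/K$.
\end{proof}

\section{Contacts between orbits and return probabilities}

Given a scale $r$, put
\[
\bar r=r^{5d},\qquad m=(\log r)^{10},\qquad m_1=(\log r)^8 .
\]
The \emph{strands} of a cube are the paths obtained by cutting only the edges that leave it. A site $x$ is \emph{good} at scale $r$ if, for every family $\cD$ of at most $m$ strands of $B(x,\bar r)$, there is a set of edges $\Gamma\subset B(x,10r)$ such that:
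\begin{itemize}
\item $\Gamma$ is connected through nodes, meets $B(x,r)$, and lies on strands outside $\cD$;
\item every arc of diameter at least $r$ in $B(x,5r)$ passes through a mirror of $\Gamma$.
\end{itemize}
This event depends only on $B(x,\bar r)$. Our induction hypothesis is
\begin{equation}\label{Hr}
\P[0\text{ is not good at scale }r]\le e^{-(\log r)^2}.
\end{equation}

Let $A(e,e',R)$ be the following event. After cutting $e$ and $e'$, the path that starts at the midpoint of $e$, in the direction of $e$, is at some time at distance at least $R$ from $e'$ and then ends at $e'$. We allow $e=e'$.

For coarse $y,y'$, let $Z(y,y')$ count the uncut arcs in $\Lambda$ that go from $B(y,10r)$ to $B(y',10r)$, avoid both cubes in between, and are at some time at distance at least $\bar r-10r$ from $y'$.

\begin{lemma}\label{boot}
Assume \eqref{Hr}, with $r\ge r_*(d)$. Let $\Lambda$ be a domain with sides at most $\exp((\log r)^{3/2})$, and with $N>10\bar r$ in the case of the cylinder. Cut each edge independently with a probability $\eps\in[0,1]$. Then:
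\begin{enumerate}
\item $\P[A(e,e',R)]\le r^{d+2}R^{-1}\log R+e^{-(\log r)^2/2}$ for $R\ge\bar r/2$.
\item Except with probability $e^{-(\log r)^4}$, we have $Z(y,y')\le m_1$ whenever $y=y'$ or $|y-y'|\ge\bar r$.
\item Except with probability $\frac12e^{-(\log r)^2/2}$, $S$ is $(r,(41r)^d)$-connected, whichever uncut arc $\gamma$ is deleted. If none is deleted, every node of $S$ in $B(y,r)$ whose orbit has diameter at least $r$ is joined to $z_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi(\eps)=\max_{e,e'}\P[A(e,e',\bar r/2)]$. This is a continuous function, and $\varphi(1)=0$. We show that $\varphi(\eps)\le2\bar r^{-1/2}$ implies (1)--(3). Since (1) gives $\varphi(\eps)\le\bar r^{-1/2}$, the lemma then follows for all $\eps$ by continuity.

We have $\E Z(y,y')\le Cr^{2d}\varphi(\eps)\le1$. Follow the orbit of each edge leaving $B(y,10r)$ until it enters one of the two cubes or meets a cut. No directed edge is used twice, so these explorations have overlap at most $2d$. Lemma \ref{explore}(2) and a union bound give (2).

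Suppose that the event in (2) holds and that all coarse points near $\Lambda$ are good. Along $\gamma$ or a closed orbit of $H$, two consecutive strands of $B(y,\bar r)$ that meet $B(y,10r)$ are separated by an arc counted in $Z(y,y)$. So at most $m_1+3\le m$ strands contain a part of $(H\cup\gamma)\cap B(y,10r)$. Take these as $\cD$, and let $z_y$ be a node of the resulting set $\Gamma_y$.

An edge of $\Gamma_y$ in $B(y,r)$ starts an arc of diameter $r$ on a strand outside $\cD$. This arc avoids $H\cup\gamma$, and it touches $\Gamma_{y'}$ for each neighbour $y'$ of $y$. If we follow the orbit of a node of $S$ in $B(y,r)$, we meet a terminal or touch $\Gamma_y$. If nothing is deleted and the orbit has diameter at least $r$, we can continue through the cuts until we touch $\Gamma_y$. This proves (3).

For (1), let $\gamma$ be the path from $e$ up to its first time at distance at least $R$ from $e'$. Condition on $\gamma$ and delete it. Its end is a source with probability $1/2$, independently of the pairings. Lemmas \ref{best} and \ref{capacity}, together with (3), give the bound.
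\end{proof}

\begin{prop}\label{step}
If $r\geq r_*(d)$ and \eqref{Hr} holds at scale $r$, then it holds at scale $r'=\bar r^2$.
\end{prop}

\begin{proof}
Apply Lemma \ref{boot} with $\eps=0$ to $\Lambda=B(0,r'^{5d})$. Goodness is independent at points more than $2\bar r$ apart. So, except with probability $e^{-(\log r')^2}$, the event in (2) holds and $B(0,10r')$ contains fewer than $\log r$ coarse points that are not good and are mutually more than $2\bar r$ apart. We show that $0$ is then good at scale $r'$.

Let $\cD'$ be a family of at most $(\log r')^{10}=Cm$ strands of $\Lambda$. Call $y$ \emph{crowded} if more than $m/2$ of them meet $B(y,10r)$. Two crowded points at distance at least $\bar r$ have at most $m_1$ of these strands in common. So $j$ such points force $|\cD'|\ge jm/2-j^2m_1$, which is impossible for $j=\lceil\log r\rceil$.

It follows that the coarse points of $B(0,8r')$ that are crowded or not good are covered by $O(\log r)$ cubes of radius $2\bar r$. Merge nearby cubes until they are $10r$ apart. Their total diameter stays $O(\bar r\log r)$, which is much smaller than $r'$. The set $\mathcal Y$ of coarse points of $B(0,8r')$ outside these cubes is connected and meets $B(0,r'/2)$.

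Let $y\in\mathcal Y$. At most $m/2+m_1\le m$ strands of $B(y,\bar r)$ meet $B(y,10r)$ and lie on $\cD'$ or on closed orbits of $\Lambda$. Exclude them to obtain $\Gamma_y$. Link neighbouring sets $\Gamma_y$ by arcs as in the previous proof, and let $\Gamma$ be the union. It is connected and lies on strands of $\Lambda$ outside $\cD'$. An arc of diameter $r'$ in $B(0,5r')$ passes within distance $r$ of some $y\in\mathcal Y$, and so it touches $\Gamma_y$.
\end{proof}

\begin{prop}\label{start}
If $p$ is small enough, then \eqref{Hr} holds for $r=\lfloor p^{-201/200}\rfloor$.
\end{prop}

\begin{proof}
Put $\ell=1/p$, $q=\ell^{1/200}$, $n=\lfloor\ell^{1/40}\rfloor$ and $\Lambda=B(0,\bar r)$, and cut edges with probability $\eps$. Let $\varphi(\eps)$ be the maximum of $\P[A(e,e',0)]$ over the pairs where $e'=e$ or $e'$ is parallel to $e$ on another line. Again $\varphi(1)=0$. We assume $\varphi(\eps)\le2\ell^{-1/20}$ and improve this bound by a factor $2$.

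\smallskip
\emph{Step 1: intact lines.} Let $W$ be the union of $H$ and at most $m$ disjoint uncut arcs in $\Lambda$. For a coarse $y$ near $\Lambda$, call a lattice line of the cube $Q=B(y,10r)$ \emph{intact} if it avoids $W$. We claim that, except with probability $e^{-(\log\ell)^8}$, at least $3n/4$ of any $n$ consecutive parallel lines of $Q$ are intact, for all $y$ and $W$.

A \emph{comb} is a set of $n$ consecutive translates of an edge in a perpendicular direction. If its edges are cut, the mean number of paths between them is at most $Cn^2\varphi\le C$. By Lemma \ref{explore}(2), this number is at most $m$ for all combs near $\Lambda$, outside an event of the required probability. Every comb then has at most $2m$ edges in $W$.

Place test edges along the $n$ lines, with spacing at most $\ell/(2q^2)$ and including both ends. They form $O(q^3)$ combs. A line has two sites with non-straight pairings within distance $\ell/q^2$ with probability $O(1/q)$. By independence, at most $n/10$ of the lines do so, except with probability $e^{-cn}$. Any other line that meets $W$ has a test edge in $W$, or contains an end of one of the arcs. Since $q^3m=o(n)$, the claim follows.

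\smallskip
\emph{Step 2: contacts.} Except with probability $e^{-cq}$, every arc or straight segment near $\Lambda$ with at most $21r$ edges meets at most $Cq$ mirrors. Indeed, each newly visited site is a mirror with probability $p$.

Now condition on the pairings and the cuts, assuming that the claim of Step 1 holds and that the bound $Cq$ holds for non-straight sites. Since a mirror may be straight, the sites are still mirrors independently, each with probability at least $cp$. There are at most $e^{(\log\ell)^{12}}$ choices of $(y,W)$. For each choice, the next two properties fail with probability at most $e^{-cq}$.

(i) \emph{Any two intact lines of $Q$ are linked by a chain of $O(\log\ell)$ intact lines, consecutive ones crossing at a mirror.} In a coordinate plane of $Q$, at least $70\%$ of the rows and of the columns are intact. Their crossings at mirrors form a random bipartite graph of mean degree at least $cq$. A given set of $j$ vertices has no neighbour in a given $40\%$ of the other side with probability at most $e^{-cjq}$. By a union bound, every set has at least twice as many neighbours as elements, or more than half of the other side as neighbours. So the diameter is $O(\log\ell)$.

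Two $(1,2)$-planes that differ only in coordinate $j$ are both met in intact lines by some $(1,j)$-plane. Hence all $(1,2)$-planes are linked. Every intact line is linked, within a plane, to an intact line in direction $1$. This proves (i).

(ii) \emph{Every arc or straight segment with $r$ edges in $B(y,5r)$ meets an intact line of $Q$ at a mirror.} It turns at most $Cq$ times, so it contains $r/(2n)$ disjoint straight stretches of $n$ sites. By Step 1, it has at least $cr$ sites on intact lines. One of them is a mirror, except with probability $e^{-cq}$.

Let $z_y$ be a node on an intact line of $Q$. Properties (i) and (ii) show that $S$ is $(r,q^2)$-connected, whichever arc $\gamma$ is deleted. For neighbouring coarse points, apply (ii) to a segment of an intact line.

\smallskip
\emph{Step 3: escape.} We show that the orbit of $e$ reaches distance $R=\ell^{13/12}$ from $e'$ before coming to $e'$, with probability $1-O(\ell^{-1/12})$. Call a site \emph{special} if it is an end of $e$ or $e'$, or if the orbit has turned there. Call a site on the current straight run \emph{dangerous} if it is special, or is aligned with a special site along another axis.

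As long as no turn occurs at a dangerous site, the line of each new run contains no special site other than its origin. In particular the orbit does not come to $e'$. Each of the first $K=\lfloor\ell^{1/3}\rfloor$ runs then has at most $K+4$ dangerous sites, and these include all previously visited sites. At each of them the conditional probability of a turn is at most $Cp$.

So, except with probability $CpK^2$, the first $K$ runs agree with those of a Markov flight, whose run lengths are independent and geometric with mean of order $\ell$. Given the directions, the first coordinate of the flight has a log-concave law. Its standard deviation is of order $\ell\sqrt K$, except with probability $e^{-cK}$. Thus the flight ends within distance $R$ of $e'$ with probability at most $CR/(\ell\sqrt K)\le C\ell^{-1/12}$.

\smallskip
Delete the arc up to distance $R$, and apply Lemmas \ref{best} and \ref{capacity}. We get
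\[
\varphi(\eps)\le C\ell^{-1/12}+Cq^2rR^{-1}\log R\le\ell^{-1/20}.
\]
By continuity, Steps 1 and 2 apply for every $\eps$. Take $\eps=0$ and $W=H\cup\cD$. The union $\Gamma$ of the intact lines of $B(0,10r)$ shows that $0$ is good.
\end{proof}

From now on $p$ is fixed, and \eqref{Hr} holds along a sequence of scales with $r_{i+1}=r_i^{10d}$. For any $\alpha>0$ and large $t$, one of these scales lies between $t^{\alpha/10d}$ and $t^\alpha$. In a domain of polynomial size, Lemma \ref{boot}(3) then holds w.o.p.\ at that scale.

A \emph{leg} of a site $v$ is the orbit that leaves $v$ along one of its $2d$ edges, stopped at its first return to $v$. The legs do not depend on the state of $v$. A leg is \emph{open} if it never returns. On $\Z^d$, let $k_\infty$ be the number of open legs of the origin, and let $\theta$ be the probability that an edge lies on an infinite orbit.

\begin{cor}\label{return}
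On $\Z^d$, uniformly in $e$ and $e'$,
\begin{equation}\label{decay}
\P[A(e,e',R)]\le R^{-1+o(1)}.
\end{equation}
The same holds in a slab of length at most $10N$ if $R\ge N^\alpha$, for any fixed $\alpha>0$. Moreover, $\theta>0$ and $\P[k_\infty\ge4]>0$.
\end{cor}

\begin{proof}
Lemma \ref{boot}(1) at a scale $r\le R^{\alpha'}$, with $\alpha'$ arbitrarily small, gives the bound in a slab. It also gives the bound for paths that stay in $B(e',R^2)$. On $\Z^d$, sum it over $R,R^2,R^4,\dots$

For a large scale $r$ of the sequence, consider the event
\begin{equation}\label{nice}
0\text{ is good, and no orbit returns to }B(0,10r)\text{ after leaving }B(0,\bar r).
\end{equation}
By \eqref{decay}, it has probability at least $1-1/r$. On this event, the strands of $B(0,\bar r)$ that meet $B(0,10r)$ lie on distinct infinite orbits. Some strand meets $B(0,r)$. Taking it as $\cD$, we see that it shares a mirror with another strand. This mirror has at least four open legs.
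\end{proof}

\section{The speed of the orbits}

\begin{prop}\label{speed}
On $\Z^d$ we have $\max_{j\le t}|X_j-X_0|\prec\sqrt t$.
\end{prop}

\begin{proof}
Call $\nu\in[\frac12,1]$ admissible if $\max_{j\le t}|X_j-X_0|\prec t^\nu$. The value $1$ is admissible. We show that if $\nu$ is admissible, then so is
\[
\nu'=\tfrac12+\big(\tfrac78-\tfrac1{2\nu}\big)_+ .
\]
Since $\nu+\frac1{2\nu}\ge\sqrt2$, we have $\nu'\le\max(\frac12,\nu-\frac1{30})$, and the proposition follows.

Let $\Lambda=B(0,2t)$. Cut the initial edge, and cut the others with probability $1/t$. We use Lemma \ref{boot}(3) at a scale $r\le t^\alpha$, with $\alpha$ arbitrarily small, so that powers of $r$ are absorbed by $\prec$. Call an orbit \emph{large} if its diameter is at least $r$. Let $b(x)=\pm1$ be the orientation of the edge from $x$ in direction $1$, if that edge is uncut, belongs to $S$ and lies on a large orbit. Otherwise let $b(x)=0$.

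\smallskip
\emph{Step 1: occupation.} For $t^\alpha\le s\le t$, every arc in $\Lambda$ has $\prec s^{d-1/2}$ edges in any cube of side $s$.

To see this, partition the edges of the cube into $O(s^{d-1/2})$ grids of $O(\sqrt s)$ edges, with spacing $s^{1-1/2d}$. Cut the edges of one grid. By \eqref{decay}, the mean number of paths joining two different ones is at most $s^{o(1)}$. By Lemma \ref{explore}(2), the number itself is $\prec1$. An arc that contains $j$ edges of the grid contains $j-1$ such paths.

\smallskip
\emph{Step 2: flux.} Let $t^\alpha\le s\le\sqrt t$. Let $\chi$ be a deterministic function supported in a cube of side $Cs$, with $|\chi|\le C$ and $|\nabla\chi|\le C/s$. We claim that
\begin{equation}\label{flux}
\sum_xb(x)\chi(x)\prec s^{d+3/4-1/\nu}.
\end{equation}
The sum equals $\sum_\gamma\pm I(\gamma)$, over paths $\gamma$ with independent signs, where $I(\gamma)$ is the discrete integral of $\chi\,dx_1$ along $\gamma$. By Hoeffding's inequality it is $\prec(\sum I(\gamma)^2)^{1/2}$.

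Divide each path into blocks of $T=\lceil s^{1/\nu}\rceil$ edges, the last block being shorter. On a block with $j$ edges, approximate the integral by the initial value of $\chi$ times the increment of $x_1$, and refine dyadically. Halving a sub-block changes the approximation by at most $C/s$ times its squared diameter. So the $i$-th level contributes $\prec2^i(j/2^i)^{2\nu}/s\le Cj^\nu$. The integral over the block is therefore $\prec j^\nu$.

The blocks that meet the support of $\chi$ lie in a cube of side $\prec s$. If $\gamma$ has $n(\gamma)$ edges in that cube, we obtain
\[
I(\gamma)^2\prec\big(n(\gamma)s/T\big)^2+\min(n(\gamma),T)^{2\nu}\le Cn(\gamma)(s/T)^2\big(n(\gamma)+T\big).
\]
Now $\sum n(\gamma)\prec s^d$, and $n(\gamma)+T\prec s^{d-1/2}$ by Step 1. This gives \eqref{flux}.

\smallskip
\emph{Step 3: the drift is small.} Let $f$ vanish at the terminals. Put $\bar f(x)=f(z_y)$, where $y$ is the coarse point nearest to $x$, and $\bar f=0$ far from $\Lambda$. Norms below are $\ell^2$ norms, and the bounds hold simultaneously for all $f$.

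By connectivity, each of the following is $\prec\cE(f)$: the norm $\|\nabla\bar f\|^2$, the sum of $(f-\bar f)^2$ over the nodes of $S$ on large orbits, and the sum of $f^2$ over its other nodes.

By goodness, every $B(y,r)$ near $\Lambda$ meets a large orbit. So w.o.p.\ every cube of side $t^{1/d+2\alpha}$ near $\Lambda$ contains a cut on a large orbit, at which $\bar f^2\prec\cE_y$. The effective resistance between two points of a cube of $\Z^d$ is bounded by a constant. Hence the maximum of $\bar f^2$ on such a cube is $\prec$ the part of $\cE(f)$ near it. Summing over cubes,
\[
\|\bar f\|^2+\|f\|^2\prec t\,\cE(f).
\]

Let $\phi_s(x)=\prod_i s^{-2}(s-|x_i|)_+$, so that $\phi_1=\delta_0$. Changing one factor at a time, we can write $\phi_s-\phi_{2s}=\operatorname{div}\psi_s$, where $s^{d-1}\psi_s$ satisfies the assumptions on $\chi$. By \eqref{flux}, and trivially for $s\le t^\alpha$,
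\[
b*\psi_s\prec t^{\nu'-1/2}\quad(s\le\sqrt t),\qquad b*\phi_s\prec t^{\nu'-1}\quad(s\asymp\sqrt t).
\]
Telescope over dyadic $s$ and sum by parts. This gives
\[
\sum_xb\bar f^2\prec t^{\nu'-1/2}\|\bar f\|\,\|\nabla\bar f\|+t^{\nu'-1}\|\bar f\|^2\prec t^{\nu'}\cE(f).
\]
Replacing $f$ by $\bar f$ on the large orbits and discarding the others costs $\prec\sqrt t\,\cE(f)$. Thus, with $\Delta_ex_1=x_1(e^+)-x_1(e^-)$, we have w.o.p.\ for $\lambda=t^{-\nu'-\alpha'}$ and any fixed $\alpha'>0$,
\begin{equation}\label{drift}
\Big|\sum_{e\in\vec S}\big(e^{\lambda\Delta_ex_1}-1\big)f(e^-)f(e^+)\Big|\le\tfrac14\cE(f).
\end{equation}

\smallskip
\emph{Step 4: exponential decay.} Let $R=t^{\nu'+2\alpha'}$, and let $h(x)$ be the probability that the walk from $x$ ends at a sink with $x_1\ge R$. Put $f=e^{-\lambda(x_1-R)}h$ at the nodes and $f=0$ at the terminals. Since $h$ is harmonic,
\[
\sum_{e\in\vec S}f(e^-)\big(f(e^-)-e^{\lambda\Delta_ex_1}f(e^+)\big)\le2\sum_{e^+\text{ a sink}}f(e^-)\le C\big(|\Lambda|\,\cE(f)\big)^{1/2}.
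\]
By \eqref{form} and \eqref{drift}, $\cE(f)\le C|\Lambda|$. At a source next to the origin, this gives $h\le C|\Lambda|^{1/2}e^{-\lambda R}$.

By Lemma \ref{best}, w.o.p.\ the path from the initial edge does not end in $\{x_1\ge R\}$. If the orbit reaches that set within $t$ steps, then the path ends there with conditional probability at least $c/t$. By symmetry, $\nu'$ is admissible.
\end{proof}

Let $v(t)=d^{-1}\E\|X_t-X_0\|_2^2$.

\begin{lemma}\label{notslow}
There is no $\eta>0$ such that $v(t)=O(t^{1-\eta})$.
\end{lemma}

\begin{proof}
Take a cube $\Lambda$ of side $L=t^2$, and cut edges with probability $1/t$. Let $f$ be harmonic at the nodes of $\vec S$, and equal to $x_1$ at the terminals and outside $\Lambda$. Along the walk from a source, $f$ is a martingale after the first, deterministic, step. Each edge is crossed once on average. So by Lemma \ref{best}, $\cE(f)$ is the conditional mean of the sum, over all paths, of their squared displacement in direction $1$.

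The paths that end on the boundary contribute $\prec L^{d-1}t$, by Proposition \ref{speed}. The others start at a cut and stop after a geometric time of mean $t$. If $v(t)=O(t^{1-\eta})$ with $\eta\le1/2$, it follows that $\E\cE(f)\le CL^dt^{-\eta}$.

On the other hand, $f(z_y)$ changes by at least $L$ along each coarse line crossing $\Lambda$ in direction $1$. By connectivity, w.o.p.\ $L^d\le r^C(\cE(f)+L^{d-1})$, where $r\le t^\alpha$ and $\alpha$ is arbitrarily small. This is a contradiction.
\end{proof}

\section{Resampling a sparse set of mirrors}

Give each mirror an independent label, uniform in $[0,1]$. The \emph{$\eps$-marks}, or simply \emph{marks}, are the mirrors with label at most $\eps$. Let $\cF_\eps$ be generated by the set of mirrors, the set of marks, and the labels and pairings of the other sites. Given $\cF_\eps$, the pairings at the marks are independent and uniform.

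A leg is \emph{proper} if it meets a mark before it returns. Let $k(v)$ be the number of proper legs of $v$. Put $L(e)=1$ if the orbit of $e$ contains a mark, and $L(e)=0$ otherwise. These quantities are $\cF_\eps$-measurable. The legs that are not proper are joined in pairs. So the pairing at a mark induces a uniform pairing of its proper legs.

Each newly visited site is a mark with probability $p\eps$. Hence an arc without marks has $\prec1/\eps$ edges, and $j$ consecutive steps meet $\prec1+\eps j$ distinct marks. An arc with $j$ edges has diameter at least $cj^{1/d}$. By \eqref{decay}, a leg on $\Z^d$ therefore returns after more than $j$ steps with probability at most $j^{-1/d+o(1)}$. Taking $j=\eps^{-1/2}$, we see that ``proper'' and ``open'' differ with probability at most $\eps^{c}$. The same is true of ``$L(e)=1$'' and ``the orbit of $e$ is infinite''.

We often use the following \emph{factorization principle}. Given $\cF_\eps$, consider explorations that read the variables attached to the marks. On the event that they have no mark in common, their joint law is that of independent explorations. So the probability of a common mark is the same in both settings, and conditional expectations of bounded functionals factorize up to a multiple of this probability.

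Follow the legs of $v$ for at most $t$ steps. On the cylinder, also stop them when $x_1$ has changed by $2N$, and assume $N\le t\le N^{5/2}$. Call $v$ \emph{tangled} if two distinct legs have a common mark other than $v$. If the past and the future of an edge have a common mark within this range, then the head of that edge is tangled or is a mark.

\begin{lemma}\label{tangled}
$\P[v\text{ is tangled}]\le\eps\,t^{1-1/d+o(1)}$.
\end{lemma}

\begin{proof}
Fix two legs, and condition on their being paired at $v$. This event has probability bounded below and is independent of the legs. A common site $w$ then gives an arc from $w$ to $w$, through $v$, with at most $2t$ edges. By translation invariance and \eqref{decay}, the mean number of such arcs with between $j$ and $2j$ edges is at most $j^{1-1/d}t^{o(1)}$. Sum over dyadic $j$. Given the pairings, each common site is a mark with probability at most $\eps$.
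\end{proof}

Put $\pi_0=0$ and $\pi_k=(k-2)/(k-1)$ for $k\ge2$. Define
\[
b=p\,\E[k_\infty\pi_{k_\infty}],\qquad a=\frac b{2d\theta}.
\]
Both are positive by Corollary \ref{return}. For the first $t$ steps of the orbit of $e$, let $\xi$ be the increment of $x_1$. Let $A$ be the sum of $\pi_{k(w)}$ over the distinct marks $w$ visited in these steps.

\begin{prop}\label{block}
There are $\sigma,\beta_0>0$ with the following property. For $0<\beta<\beta_0$ there is $\eta>0$ such that, on $\Z^d$, for large $t$ and $t^{\beta/4}\le\eps t\le t^\beta$, each of
\[
\E\Big[\frac\xi{\sqrt t}\,\Big|\,\cF_\eps\Big],\qquad
\E\Big[\frac{\xi^2}t\,\Big|\,\cF_\eps\Big]-\sigma^2L(e),\qquad
\E\Big[\frac A{\eps t}\,\Big|\,\cF_\eps\Big]-aL(e)
\]
has $L^1$ norm at most $t^{-\eta}$. Moreover $v(t)=\theta\sigma^2t+O(t^{1-\eta})$.
\end{prop}

\begin{proof}
Let $F=F(e)$ be $\xi/\sqrt t$, $\xi^2/t$ or $A/(\eps t)$, and let $h(e)=\E[F(e)|\cF_\eps]$. By Proposition \ref{speed}, $F\prec1$. Moving the starting edge by $\prec1/\eps$ steps along the orbit changes $F$ by $\prec t^{-\beta/8}$. Also $F\prec t^{-\beta/8}$ if $L(e)=0$. For $\beta_0$ small, a site is tangled with probability at most $t^{-\beta}$.

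\smallskip
\emph{Step 1: the legs of one site.} For a proper leg $i$ of the origin, compute $F$ along the leg, counting the origin as a mark and setting $F=0$ if the leg returns within $t$ steps. Let $h_i$ be its conditional expectation given $\cF_\eps$. It does not depend on the state of the origin. It differs in mean by at most $t^{-\beta/9}$ from the value of $h$ on the first edge of the leg.

Condition on the origin being a mark, and write $k=k(0)$. An orbit arriving by the proper leg $j$ leaves, after $\prec1/\eps$ steps, by a uniformly chosen other proper leg. So the value of $h$ on the arriving edge is $(k-1)^{-1}\sum_{i\ne j}h_i$, up to an error of mean $O(t^{-\beta/9})$. With the same error, it equals the value of $h$ at the departure from the preceding mark.

The arcs between marks match departures and arrivals one to one. By translation invariance, the mean of
\[
\sum_ih_i^2-\sum_j\Big(\frac1{k-1}\sum_{i\ne j}h_i\Big)^2=\Big(1-\frac1{(k-1)^2}\Big)\sum_i(h_i-\bar h)^2
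\]
is therefore at most $t^{-\beta/10}$. Here $\bar h$ is the average of the $h_i$. So on $\{k\ge4\}$ the $h_i$ agree up to $Ct^{-\beta/20}$ in mean. This holds without conditioning on the origin, since the $h_i$ do not depend on its state.

\smallskip
\emph{Step 2: the edges of one cube.} Choose a scale $r$ of the sequence with $t^{c\beta}\le r$ and $\bar r^{10d}\le t^{\beta/100}$. With probability $1-O(1/r)$, the event \eqref{nice} holds and $B(0,\bar r)$ contains no mark.

Along each strand, in each direction, $h$ is then constant up to the shift error above. At a mirror of $B(0,10r)$ shared by two strands there are at least four proper legs. Step 1 identifies the values of $h$ on both strands, in both directions. By goodness with $\cD=\emptyset$, all strands meeting $B(0,r)$ are linked by at most $Cr^d$ such contacts. By goodness with one strand excluded, each of them has at least one contact.

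Adding the errors over all sites of $B(0,10r)$, we obtain for directed edges $e,e'$ in $B(0,r)$
\[
\E\big[L(e)L(e')\,|h(e)-h(e')|\big]\le r^{-1/2}.
\]

\smallskip
\emph{Step 3: the common value.} Take a regular grid of $n\asymp r^{1/3}$ directed edges in $B(0,r)$, using all directions equally often. By \eqref{decay}, the orbit of one of them runs into another with probability at most $r^{-1/3+o(1)}$.

Explore each orbit for $t$ steps, or until it does so. Explore also the legs of the marks that it visits, up to the next mark and for at most $t$ steps. These explorations have bounded overlap. By Lemma \ref{explore}(1), the grid averages of $FL$ and of $L$ are within $r^{-1/7}$ of their means in $L^1$. The conditional expectation of the first average is the average of $hL$. With Step 2, this gives
\begin{equation}\label{const}
\E\big|h(e)-L(e)\,\overline{\E}F/\theta\big|\le t^{-\eta}
\end{equation}
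for some $\eta>0$, where $\overline\E$ includes the average over the direction of $e$.

\smallskip
\emph{Step 4: the constants.} By symmetry $\overline\E\xi=0$ and $\overline\E\xi^2=v(t)$.

The $j$-th step contributes to $A$ when it arrives at a mark along a leg that does not return within $j$ steps. For $j\ge\sqrt t$, this means that the leg is open, up to probability $t^{-c}$. By stationarity, $\overline\E A=\eps t\,(b/2d+O(t^{-c}))$.

Let $t'\le t$, and let $\xi'$ be the increment of $x_1$ over the $t'$ steps before $e$. Then $v(t+t')-v(t)-v(t')=2\overline\E[\xi\xi']$. By the factorization principle, Lemma \ref{tangled} and \eqref{const}, this is $O(t^{1-\eta})$, after decreasing $\eta$. So $w(t)=\lim_j2^{-j}v(2^jt)$ exists and equals $v(t)+O(t^{1-\eta})$. The same estimate shows that $w$ is additive, so $w(t)=\theta\sigma^2t$ for some $\sigma\geq0$. Lemma \ref{notslow} gives $\sigma>0$.
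\end{proof}

In particular, the limit in Theorem \ref{main} exists, and
\begin{equation}\label{kappa}
\kappa=d\theta\sigma^2\in(0,\infty).
\end{equation}

We now pass to the cylinder. Let $u(x)=(2x_1-N-1)/N$. It equals $\pm1$ at the midpoints of the edges leaving $\Lambda_N$. Let $\tau$ be the time at which the orbit reaches such an edge.

\begin{prop}\label{exit}
Let $0<\beta<\beta_0$ and $\eps=N^{-2+\beta}$. There is $\eta\in(0,\beta/100)$ such that, for large $N$, every directed edge $e$ of $\Lambda_N$ and every $j\le N^{2+\eta}$,
\[
\E\big|\E[u(X_{j\wedge\tau})|\cF_\eps]-u(X_0)\big|\le N^{-\eta},\qquad
\P[L(e)=1,\ \tau>j]\le CN^2/j .
\]
\end{prop}

\begin{proof}
Let $\eta_1\le\beta$ be an exponent given by Proposition \ref{block}. Put $\delta=\eta_1/100$, $\eta=\delta/5$ and $t=\lfloor N^{2-\delta}\rfloor$. A block of $t$ steps, together with the legs needed to compute $A$, stays w.o.p.\ in a ball of radius $N/4$. So Proposition \ref{block} applies on the cylinder.

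Let $z_i=u(X_{it})$, and let $A_i$ be the value of $A$ on the block starting at time $it$. Let $\cG_i$ be generated by $\cF_\eps$ and the orbit up to time $it$. Suppose that $it\le N^{2+\eta}$ and $it<\tau$. By stationarity and Lemma \ref{tangled}, this block has a mark in common with its past with probability at most $N^{-1/d}$, if $\beta_0$ is small. The factorization principle and stationarity then give, on $\{L(e)=1,\ \tau>it\}$,
\begin{equation}\label{mart}
\begin{gathered}
\E[z_{i+1}-z_i|\cG_i]\approx0,\qquad \E[(z_{i+1}-z_i)^2|\cG_i]\approx4\sigma^2t/N^2,\\
\E[A_i/(\eps t)|\cG_i]\approx a,
\end{gathered}
\end{equation}
with errors of mean at most $N^{-\eta_1}$. There are at most $N^{2\delta}$ blocks, and within each of them $u$ varies by $\prec N^{-\delta/2}$.

Stop at the first block that ends after time $j\wedge\tau$. The first relation in \eqref{mart} gives the first estimate on $\{L(e)=1\}$. On $\{L(e)=0\}$, the orbit has diameter $\prec N^{1-\beta/2}$. The first two relations applied to $z_i^2$ give $\E[j\wedge\tau;L(e)=1]\le CN^2$, which implies the second estimate.
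\end{proof}

\section{Convergence of the average number of crossing orbits}

\begin{prop}\label{mean}
Let $0<\beta<\beta_0$ and $\eps=N^{-2+\beta}$. For some $c>0$,
\[
\E\cN=\kappa N^{d-2}+O(N^{d-2-c}),\qquad\Var\E[\cN|\cF_\eps]=O(N^{d-2-c}).
\]
\end{prop}

\begin{proof}
Take $\eta$ from Proposition \ref{exit}. Put $n=\lfloor N^{\eta/10}\rfloor$, $t=\lfloor N^2/n\rfloor$ and $t_1=nN^2$. For a directed edge $e$ inside $\Lambda_N$, let $s^-(e)=\pm1$ be the side through which its backward orbit leaves $\Lambda_N$, if this happens within $t_1$ steps. Otherwise let $s^-(e)=0$. Put
\[
\Delta_e=u(X_{t\wedge\tau})-u(X_0),\qquad W_e=s^-(e)-u(X_0).
\]

\emph{Step 1: an identity.} Consider a directed path through $\Lambda_N$, from side $s$ to side $s'$. Let $u_j$ be the value of $u$ after $j$ steps, extended by $s$ before the entrance and by $s'$ after the exit. With $\Delta_j=u_{j+t}-u_j$, we have
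\[
\sum_j\Delta_j=t(s'-s),\qquad\sum_ju_j\Delta_j=-\tfrac12\sum_j\Delta_j^2 .
\]
The second relation also holds around a closed orbit. The sum of $-s(s'-s)$ over the two directions of a path is $4$ if the path crosses, and $0$ otherwise. Therefore
\begin{equation}\label{identity}
4\cN=\frac1{2t}\sum_e\Delta_e^2-\frac1t\sum_eW_e\Delta_e+R,
\end{equation}
where $R$ is the sum over directed paths of
\[
\frac1{2t}\sum_{j\le0}\Delta_j^2-\frac st\sum_{j>t_1}\Delta_j .
\]

These terms are bounded by a constant. The second part vanishes unless the path has more than $t_1$ edges, and there are at most $CN^d/t_1$ such paths. The first part is $\prec\min(\lambda^2,t)/N^2$ for a path that reaches depth $\lambda$. By Proposition \ref{speed}, such a path spends at least $\lambda^2N^{-\alpha}$ steps within depth $\lambda$. So the number of these paths is $\prec N^{d-1}/\lambda$.

Hence the absolute values of the terms of $R$ have sum $\prec N^{d-2}/\sqrt n$. The paths are explorations with bounded overlap. By Lemma \ref{explore}(1), both $\E R$ and $\Var R$ are $\prec N^{d-2}/\sqrt n$.

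\smallskip
\emph{Step 2: the mean.} All but a fraction $\prec n^{-1/2}$ of the edges are so far from the faces that w.o.p.\ $\tau>t$. So the first sum in \eqref{identity} has mean
\[
\frac1{2t}\cdot2dN^d\cdot\frac4{N^2}\,v(t)\,(1+O(N^{-c}))=4\kappa N^{d-2}(1+O(N^{-c})).
\]
The explorations for $W_e$ and $\Delta_e$ have a common mark with probability at most $N^{-1/d}$, by Lemma \ref{tangled}. By the factorization principle and Proposition \ref{exit}, $|\E[W_e\Delta_e]|\le CN^{-\eta}$. The second sum thus has mean $O(N^{d-2}nN^{-\eta})$. This proves the first estimate.

\smallskip
\emph{Step 3: the variance.} The terms of the first sum are $\prec N^{-2}$, and their explorations have overlap $Ct$. Its variance is $\prec tN^{d-4}\le N^{d-2}/n$.

For the second sum, take $n$ further independent copies of the pairings at the marks. Let $W_e^{(i)}$ be $W_e$ computed with the $i$-th copy, and let $\widehat W_e$ be their average. By the factorization principle,
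\[
\E[(W_e-\widehat W_e)\Delta_e|\cF_\eps]=\E[Y_e|\cF_\eps],
\]
where $Y_e$ is the difference of $W_e\Delta_e$ and $W_e^{(1)}\Delta_e$, each multiplied by the indicator that its two explorations have a common mark. We have $\E Y_e^2\le CN^{-1/d}$, and the overlap is $Ct_1$. So $t^{-1}\sum_eY_e$ has variance $\prec N^{d-2}n^3N^{-1/d}$.

It remains to treat $t^{-1}\sum_e\widehat W_e\Delta_e$, by Lemma \ref{explore}(3). The variables are the data of $\cF_\eps$ at each site and, separately, each copy of the pairing at each mark. In the first phase we explore the $n$ backward orbits, with overlap $D_1=Cnt_1$. In the second we explore the $t$ forward steps, with overlap $D_2=Ct$.

Given $\cF_\eps$, the first phase is independent of $\Delta_e$. So the conditional mean after this phase is $\widehat W_e\,\E[\Delta_e|\cF_\eps]$, whose second moment is at most $CN^{-\eta}$. Proposition \ref{exit} for the backward orbit gives
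\[
\E[\widehat W_e^2;L(e)=1]\le C/n+\E\big[\E[W_e|\cF_\eps]^2;L(e)=1\big]\le C/n .
\]
Also $\Delta_e^2\prec1/n$ always, and $\Delta_e^2\prec N^{-\beta}$ if $L(e)=0$. Hence $\E[\widehat W_e^2\Delta_e^2]\prec n^{-2}$. The variance of the conditional expectation is therefore
\[
\prec\frac{N^d}{t^2}\big(nt_1N^{-\eta}+tn^{-2}\big)\le CN^{d-2}\big(n^4N^{-\eta}+n^{-1}\big).\qedhere
\]
\end{proof}

\section{Fluctuations of the number of crossing orbits}

Fix $\beta<\beta_0$, and take $\eta$ and $\delta$ from Proposition \ref{exit} and its proof. We use two densities of marks,
\[
\eps'=N^{-2+\beta},\qquad\eps\le\eps_*=N^{-2+\eta/100}.
\]
In this section, $L(e)$, $k(v)$ and the words ``proper'' and ``tangled'' refer to the $\eps'$-marks, and $\cF'=\cF_{\eps'}$. A second \emph{replica} of the configuration is obtained by resampling the pairings at the $\eps$-marks.

Put $\mu=a\eps N^2$, and let $G_\mu$ be the solution on $[-1,1]$ of
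\begin{equation}\label{ode}
\mu G_\mu-2\sigma^2G_\mu''=4\sigma^2,\qquad G_\mu(\pm1)=0 .
\end{equation}
Then $0\le G_\mu\le4\sigma^2/\mu$, and the first three derivatives of $G_\mu$ are $O(1+\mu)$.

\begin{lemma}\label{replica}
Let $s$ and $s'$ be the sides through which the orbit of $e$ leaves $\Lambda_N$ in the two replicas, with value $0$ if it does not leave. Let $u=u(X_0)$. On average over the directed edges $e$ of $\Lambda_N$,
\begin{align*}
\E\big|\E[s|\cF']-uL(e)\big|&\le CN^{-\eta},\\
\E\big|\E[ss'|\cF']-(u^2+G_\mu(u))L(e)\big|&\le N^{-\eta/4}.
\end{align*}
\end{lemma}

\begin{proof}
If $L(e)=0$, then w.o.p.\ $s=s'=0$, unless $e$ is within distance $N^{1-\beta/4}$ of a face. On $\{L(e)=1\}$, the first estimate is Proposition \ref{exit} with $j=\lfloor N^{2+\eta}\rfloor$.

For the second, assume $L(e)=1$ and put $t_1=N^{2+\eta/2}$. We discard the event $\{\tau>t_1\}$. We also discard the events that the first replica visits, before $\tau\wedge t_1$, a tangled $\eps'$-mark, or an $\eps$-mark within distance $N^{1-\beta/4}$ of a face. By Proposition \ref{exit}, Lemma \ref{tangled} and stationarity, the total probability is $O(N^{-\eta/2})$ on average over $e$.

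Let $\zeta$ be the time at which the first replica reaches a mark from which the second one leaves by a different proper leg. Until then, both follow the same arcs between distinct $\eps'$-marks. Given $\cF'$ and the first replica, this separation occurs at each new $\eps'$-mark $w$ with probability $(\eps/\eps')\pi_{k(w)}$.

Use the blocks of \eqref{mart}. Given no earlier separation, the probability of a separation in block $i$ is $(\eps/\eps')A_i$, up to the square of this quantity. By \eqref{mart}, its conditional mean is $\mu t/N^2$ up to small errors.

Let $g(z)=z^2+G_\mu(z)$. Put $Z_i=g(z_i)$ if $\zeta>it$, and $Z_i=u(X_\zeta)^2$ otherwise. By Taylor's formula and \eqref{mart}, before separation and exit the conditional mean of $Z_{i+1}-Z_i$ is
\[
\frac t{N^2}\Big(2\sigma^2g''(z_i)-\mu\big(g(z_i)-z_i^2\big)\Big),
\]
up to an error of mean $\prec(1+\mu)^2N^{-3\delta/2}$. The displayed expression vanishes by \eqref{ode}. There are $O(N^{\delta+\eta/2})$ blocks, and $g(\pm1)=1$. Hence
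\begin{equation}\label{stopped}
\E[u(X_{\zeta\wedge\tau})^2|\cF']=g(u),
\end{equation}
up to an error of mean $O(N^{-\eta/2})$.

If $\tau<\zeta$, then $ss'=1=u(X_\tau)^2$. Otherwise the replicas leave an $\eps$-mark $w$ by two distinct proper legs, and their common past lies on a third. By the factorization principle, the conditional mean of $ss'$, given $\cF'$ and this past, is the product of the conditional means given $\cF'$ of the exit sides of the two legs. The error is controlled by the probability that two of the three legs have a common mark. That probability is the same whether they are taken in one replica or in different ones.

By the first estimate, Proposition \ref{exit} and Lemma \ref{tangled}, the product is $u(w)^2$ up to a total error of mean $O(N^{-\eta})$, on average over $w$. This error depends on the legs of $w$, and not on whether $w$ is a mark. Sum it over all $\eps$-marks visited before $\tau\wedge t_1$. Since the dynamics is a bijection, the average over $e$ of this sum is at most $C\eps t_1N^{-\eta}\le N^{-\eta/3}$. With \eqref{stopped}, this proves the lemma.
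\end{proof}

\begin{prop}\label{fluct}
For some $c>0$,
\[
\E\Var(\cN|\cF_{\eps_*})=\tfrac23\kappa N^{d-2}+O(N^{d-2-c}).
\]
Moreover, $N^{-(d-2)/2}(\cN-\E[\cN|\cF_{\eps_*}])$ converges in law to a centred Gaussian of variance $\frac23\kappa$.
\end{prop}

\begin{proof}
As $\eps$ decreases from $\eps_*$ to $0$, the process $\E[\cN|\cF_\eps]$ is a martingale. Each remaining mark is revealed at rate $1/\eps$, and the jumps are bounded by $d$. Its predictable quadratic variation is
\begin{equation}\label{qv}
Q=\int_0^{\eps_*}\sum_{v\text{ an }\eps\text{-mark}}q_v\,\frac{d\eps}\eps,
\end{equation}
where $q_v$ is the variance, over the pairing at $v$, of the conditional mean of $\cN$ given $\cF_\eps$ and that pairing.

Equivalently, $q_v=\E[Y_v|\cF_\eps]$. Here $Y_v$ is the covariance of the values of $\cN$ in the two replicas, when they share the pairing at $v$ and only this pairing is averaged. It is bounded, and it is determined by the legs of $v$ in the two replicas, followed until they return or leave $\Lambda_N$.

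\smallskip
\emph{Step 1: the mean of $Y_v$.} We may ignore the sites within distance $N^{1-\beta/4}$ of a face. For the other sites, w.o.p.\ the legs that are not proper stay in $\Lambda_N$, and they are the same in both replicas. Except with probability $O(N^{-\eta})$, each of the $k=k(v)$ proper legs leaves $\Lambda_N$ without returning, through sides $s_i$ and $s_i'$ in the two replicas.

Let $M_{ij}$ be the indicator that the proper legs $i,j$ are paired. Up to a constant that does not depend on the pairing, $\cN$ equals $-\frac12\sum_{i<j}M_{ij}s_is_j$. Since $\sum_jM_{ij}=1$, we may replace $s_i$ by $s_i-u$, where $u=u(v)$. Thus
\[
Y_v=\frac14\sum_{i<j}\sum_{l<m}\Cov(M_{ij},M_{lm})\,(s_i-u)(s_j-u)(s_l'-u)(s_m'-u).
\]
Given $\cF'$, the expectation factorizes over the legs, by Lemma \ref{tangled} and the factorization principle. By Lemma \ref{replica}, a leg that occurs once in a product gives a factor close to $0$. A leg that occurs twice gives a factor close to $G_\mu(u)$. So only the terms with $(i,j)=(l,m)$ remain. We have
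\[
\sum_{i<j}\Var M_{ij}=\binom k2\frac{k-2}{(k-1)^2}=\frac{k\pi_k}2 .
\]
On average over $v$, we conclude that
\begin{equation}\label{Yv}
p\,\E Y_v=\frac b8\,G_\mu(u(v))^2+O(N^{-\eta/4}).
\end{equation}

\smallskip
\emph{Step 2: the constant.} A site is an $\eps$-mark with probability $p\eps$, independently of $Y_v$. Insert \eqref{Yv} in \eqref{qv}, and change variables from $\eps$ to $\mu$. The error in \eqref{Yv} contributes $O(\eps_*N^{d-\eta/4})$. The range $\mu>a\eps_*N^2$ contributes $O(N^{d-2-\eta/100})$, because $G_\mu\le4\sigma^2/\mu$. Hence
\[
\E Q=\frac b{16a}\,N^{d-2}\int_0^\infty d\mu\int_{-1}^1G_\mu(z)^2\,dz+O(N^{d-2-c}).
\]
Let $\mathcal H=-2\sigma^2\partial_z^2$ with Dirichlet conditions, so that $G_\mu=(\mu+\mathcal H)^{-1}4\sigma^2$. Since $\int_0^\infty(\mu+\mathcal H)^{-2}d\mu=\mathcal H^{-1}$ and $G_0(z)=1-z^2$, the double integral equals
\[
4\sigma^2\int_{-1}^1(1-z^2)\,dz=\frac{16\sigma^2}3 .
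\]
Finally $b/a=2d\theta$. By \eqref{kappa}, $\E Q=\frac23\kappa N^{d-2}+O(N^{d-2-c})$. This is the first assertion.

\smallskip
\emph{Step 3: concentration of $Q$.} Replace $Y_v$ by $0$ if one of its legs meets more than $K=N^{2\eta}$ $\eps$-marks. By Proposition \ref{exit}, this happens with probability $O(N^{-\eta})$. So $Q$ changes by $O(\eps_*N^{d-\eta})=o(N^{d-2})$ in mean.

The truncated explorations started from the $\eps$-marks have overlap $CK$. Indeed, a leg through a given site must start at one of the first $K+1$ marks on a backward orbit from that site. By Lemma \ref{explore}(1), the sum in \eqref{qv} then has variance at most $CK\eps N^d\log N$. Integrating its standard deviation gives
\[
\E|Q-\E Q|\le o(N^{d-2})+C\big(K\eps_*N^d\log N\big)^{1/2}=o(N^{d-2}),
\]
since $d\geq3$ and $\eta$ is small.

We now use the martingale central limit theorem \cite[Chapter 5]{LS}. If square integrable martingales start from $0$, have jumps bounded by constants tending to $0$, and have total predictable quadratic variations converging in probability to a constant, then their terminal values converge in law to a centred Gaussian with that variance. It gives the second assertion.
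\end{proof}

\section{Fick's law}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{start} and \ref{step} establish \eqref{Hr} along a sequence of scales when $p$ is small, so all the results above apply. The existence and positivity of $\kappa$ is \eqref{kappa}. Statement (1) is the first part of Proposition \ref{mean}.

The second part of that proposition, with exponent $\eta/100$, gives $\Var\E[\cN|\cF_{\eps_*}]=O(N^{d-2-c})$. Together with Proposition \ref{fluct}, this proves (2) and (3).

For (4), we use the relation between current and crossings from \cite{L,CL}. A particle on a closed orbit passes a given section equally often in both directions, so it does not contribute to $\overline J(l)$. After a finite time, a directed path entering from side $\pm$ carries only particles injected by that reservoir. Each of its edges is then occupied with asymptotic frequency $\rho_\pm$. The net number of passages of the path through the section is $1$ if it crosses from left to right, $-1$ if it crosses from right to left, and $0$ otherwise. Hence, almost surely,
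\[
\overline J(l)=(\rho_--\rho_+)\,\frac{\cN}{N^{d-1}} .
\]
By (1), (2) and Chebyshev's inequality, $\cN/N^{d-2}\to\kappa$ in probability. This proves (4).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} T. van Aardenne-Ehrenfest and N. G. de Bruijn, Circuits and trees in oriented linear graphs, Simon Stevin 28 (1951).
\bibitem{AGMRS} Y. Alekseev, M. G\"o\"os, K. Myasnikov, A. Riazanov and D. Sokolov, Sampling permutations with cell probes is hard, arXiv:2512.02724.
\bibitem{BNPP} G. Basile, A. Nota, F. Pezzotti and M. Pulvirenti, Derivation of the Fick's law for the Lorentz model in a low density regime, Commun. Math. Phys. 336 (2015).
\bibitem{BIL} C. Beck, R. Impagliazzo and S. Lovett, Large deviation bounds for decision trees and sampling lower bounds for AC$^0$-circuits, FOCS 2012.
\bibitem{BB} C. W. J. Beenakker and M. B\"uttiker, Suppression of shot noise in metallic diffusive conductors, Phys. Rev. B 46 (1992).
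\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, Commun. Math. Phys. 78 (1981).
\bibitem{Ch} S. Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.
\bibitem{CL} Y. Chiffaudel and R. Lefevere, The mirrors model: macroscopic diffusion without noise or chaos, arXiv:1506.04727.
\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Commun. Math. Phys. 34 (1973).
\bibitem{DDR} B. Derrida, B. Dou\c cot and P.-E. Roche, Current fluctuations in the one-dimensional symmetric exclusion process with open boundaries, J. Stat. Phys. 115 (2004).
\bibitem{EGH} D. Elboim, A. Gloria and F. Hern\'andez, Diffusivity of the Lorentz mirror walk in high dimensions, arXiv:2505.01341.
\bibitem{ES} D. Elboim and A. Sly, Infinite cycles in the interchange process in five dimensions, arXiv:2211.17023.
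\bibitem{F} D. A. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975).
\bibitem{KT} G. Kozma and B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices, Ann. Probab. 45 (2017).
\bibitem{L} R. Lefevere, Fick's law in a random lattice Lorentz gas, Arch. Ration. Mech. Anal. 216 (2015), arXiv:1404.5694.
\bibitem{LT} R. Lefevere and H. Tasaki, Hierarchical Lorentz mirror model: normal transport and a universal $2/3$ mean--variance law, arXiv:2602.07988.
\bibitem{LS} R. Sh. Liptser and A. N. Shiryaev, \emph{Theory of Martingales}, Kluwer, 1989.
\bibitem{LuT} C. Lutsko and B. T\'oth, Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit, Commun. Math. Phys. 379 (2020).
\bibitem{NSSO} A. Nahum, P. Serna, A. M. Somoza and M. Ortu\~no, Loop models with crossings, Phys. Rev. B 87 (2013).
\bibitem{RC} Th. W. Ruijgrok and E. G. D. Cohen, Deterministic lattice gas models, Phys. Lett. A 133 (1988).
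\end{thebibliography}

\end{document}
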